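\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Stein's method, heat kernel, and linear statistics]{Stein's method, heat kernel, and linear statistics of logarithmic and Coulomb gases in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a central limit theorem for smooth linear statistics of the logarithmic gas on a sphere, or on any compact connected submanifold of Euclidean space, in every dimension and at every temperature. For the Coulomb gas in $\R^d$, $d\geq 3$, we prove Gaussian free field fluctuations at every temperature for almost every potential, as the number of particles tends to infinity outside a set of density zero. The second result extends to Riesz gases on compact manifolds with any exponent $0<s<d$.
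\end{abstract}

\maketitle

\section{Introduction}

Much work has been devoted to the fluctuations of particles with long range repulsion. Let $0\le s<d$, and put $g(z)=|z|^{-s}$ if $s>0$ and $g(z)=-\log|z|$ if $s=0$. The Riesz gas on a $d$-dimensional space, with potential $V$ and inverse temperature $\beta$, has density proportional to
\begin{equation}\label{gibbs}
\exp\Big(-\beta N^{-s/d}\Big[\sum_{i<j}g(x_i-x_j)+N\sum_{i=1}^N V(x_i)\Big]\Big).
\end{equation}
It is called the logarithmic gas when $s=0$, and the Coulomb gas when $s=d-2$. For smooth $f$, one expects $\sum_i f(x_i)$ to be asymptotically normal with variance of order $N^{s/d}$.

For the logarithmic gas in dimension one, this was proved for all $\beta$ by Johansson \cite{J}; see \cite{JW} for gases on curves. In dimension two it is due to Rider and Vir\'ag \cite{RV} and Ameur, Hedenmalm and Makarov \cite{AHM} when $\beta=2$, and to Lebl\'e and Serfaty \cite{LS} and Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY} in general. Boursier \cite{B} treated Riesz gases on the circle. Peilen and Serfaty \cite{PS} study the range $d-2<s<d$ and obtain a central limit theorem for small $s$ at small mesoscopic scales. They leave aside the range $s<d-2$, which contains the logarithmic gas as soon as $d\ge3$. For that gas we know of central limit theorems only at temperatures growing with $N$, as in \cite{DGR}.

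For the Coulomb gas in dimension $d\geq 3$, the closest work is that of Serfaty \cite{S}. At fixed $\beta$ she bounds the fluctuations by $O(N^{1-2/d})$, the square of the expected order. She also derives a central limit theorem from two unproved hypotheses: the absence of a phase transition, and an improved error term in the expansion of the free energy. See \cite{BLS} for a recent discussion of the predicted variance.

The present paper has two main results. Theorem \ref{logthm} settles the problem for the logarithmic gas on compact manifolds, for all $d$ and $\beta$ and every potential whose equilibrium density is smooth and positive. It also covers the bulk of the gas in $\R^d$ for even $d$. For instance, if $N$ points on the unit sphere $S^d$ have density proportional to $\prod_{i<j}|x_i-x_j|^\beta$, and $f$ is smooth with mean zero, then $\sum_i f(x_i)$ converges to a centered normal variable with variance
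\[ \frac{2}{\beta\,(d-1)!}\sum_{\ell\ge1}\ell(\ell+1)\cdots(\ell+d-1)\,\|f_\ell\|_2^2 .\]
Here $f_\ell$ is the spherical harmonic component of degree $\ell$, and the norm refers to the uniform probability measure.

Theorem \ref{generic} concerns all $0\le s<d$. For the Coulomb gas in $\R^d$, $d\ge3$, at any temperature, it gives asymptotic normality of bulk statistics together with
\[ \Var\Big(\sum_i f(x_i)\Big)\sim \frac{N^{1-2/d}}{\beta(d-2)|S^{d-1}|}\int|\nabla f|^2 . \]
Nothing is assumed about phase transitions. The theorem is, however, a statement about generic potentials. It holds for almost every small perturbation of a given $V$, for all test functions at once, when $N$ avoids a sparse set. It also holds in probability for perturbations of any size $\alpha_N\gg N^{-2/d}$ tending to zero. For $s>0$ we do not prove the central limit theorem for a prescribed, unperturbed potential such as $|x|^2$.

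Our starting point is the idea of Fulman \cite{F}, who ran the heat flow on a compact Lie group for a short time and used Stein's method to show that approximate eigenfunctions of the Laplacian are nearly normal. Related infinitesimal arguments are due to Meckes \cite{Me}, and the method was carried to one-dimensional gases in \cite{W}, \cite{LLW}, \cite{B}. In higher dimensions the difficulty is the remainder $R$ in the eigenfunction relation, called the anisotropy in \cite{LS}. Energy estimates only show that it is $O(N^{s/2d})$, and one needs its variance to tend to zero. In \cite{LS}, \cite{BBNY}, \cite{S}, \cite{PS} this is approached through expansions of the free energy. We use two other arguments. First, $\Var(R)$ is essentially the excess of the true variance over the predicted one, and this excess can be integrated along a line of potentials. Second, for $s=0$ we show that $R$ is nearly constant by rotating small ellipsoids of particles inside the gas.

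Both arguments have antecedents. The nonnegativity of the excess is an inequality of Cram\'er--Rao or Mermin \cite{Mer} type, and averaging over a small perturbation is familiar from spin glasses \cite{GG}. The second argument expresses the principle that matter in equilibrium supports no shear stress \cite{SBK}, and its bookkeeping resembles Tartar's H-measures \cite{T}.

Section \ref{back} states the hypotheses and collects what we need about Stein's method and the heat kernel. Section \ref{riesz} deals with Coulomb and Riesz gases, and Section \ref{log} with the logarithmic gas.

\section{Stein's method and heat kernel estimates}\label{back}

We use Stein's method in the following standard form, where $d_{TV}$ is total variation distance.

\begin{lemma}\label{stein}
Let $W,R,\Gamma$ be integrable random variables with $\ee[(W+R)\phi(W)]=\ee[\Gamma\phi'(W)]$ for all bounded $C^1$ functions $\phi$ with bounded derivative. Then for $\sigma>0$,
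\[ d_{TV}(W,N(0,\sigma^2))\le 2\sigma^{-2}\,\ee|\Gamma-\sigma^2|+2\sigma^{-1}\,\ee|R|.\]
\end{lemma}

\begin{proof}
Let $h:\R\to[0,1]$ be continuous and $Z$ standard normal. The equation $\sigma^2\phi'(x)-x\phi(x)=h(x)-\ee h(\sigma Z)$ has a solution with $|\phi|\le2/\sigma$ and $|\phi'|\le 2/\sigma^2$ \cite[Section 3.3]{NP}. Then $\ee h(W)-\ee h(\sigma Z)=\ee[(\sigma^2-\Gamma)\phi'(W)+R\phi(W)]$.
\end{proof}

We now describe the gases considered. The particles lie on a smooth $d$-dimensional submanifold $M\subset\R^D$ without boundary. Densities and divergences refer to its volume measure $dx$, and $|x-y|$ is the distance in $\R^D$. We fix $\beta>0$ and a continuous potential $V$. We assume that there is a bounded, compactly supported probability density $\mu$ on $M$, the equilibrium density, and a constant $c_V$, such that
\[ \zeta=g*\mu+V-c_V \]
is nonnegative, vanishes on the support of $\mu$, and satisfies $\int_M e^{-t\zeta}dx<\infty$ for some $t>0$. Let $U\subset M$ be an open set on which $\mu$ is smooth and positive. We always work in one of two cases:
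\begin{itemize}
\item[(A)] $M$ is compact and connected, $U=M$, and $0\le s<d$ is arbitrary;
\item[(B)] $M=\R^d=\R^D$, $s\geq0$, and $d-s$ is a positive even integer.
\end{itemize}
Case (A) includes the sphere with $V=0$. Case (B) includes the Coulomb gas with a smooth confining potential, $U$ being the part of the interior of the support of $\mu$ where $\Delta V>0$.

Write $I(\rho)=\iint g(x-y)\rho(x)\rho(y)\,dx\,dy$. If $\rho$ is smooth, compactly supported and of integral zero, then $I(\rho)$ is a positive multiple of $\int_{\R^D}|\xi|^{s-D}|\widehat{\rho\,dx}(\xi)|^2d\xi$. The next lemma defines the limiting variance.

\begin{lemma}\label{solve}
For $f\in C_c^\infty(U)$ there is a smooth vector field $b_f$, compactly supported in $U$, such that $\rho_f=-\dv b_f$ satisfies $g*\rho_f=f+\mathrm{const}$ on $M$. The map $f\mapsto b_f$ is linear, independent of $\mu$, and continuous in the $C^\infty$ topology. In case (B) it does not enlarge supports. The quantity
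\[ \sigma^2(f)=I(\rho_f)=\int f\rho_f\,dx=\int b_f\cdot\nabla f\,dx \]
is positive unless $f$ is constant.
\end{lemma}

\begin{proof}
In case (B), let $k=(d-s)/2$. Then $g$ is a multiple of the fundamental solution of $(-\Delta)^k$, and we take $b_f$ to be the corresponding multiple of $\nabla(-\Delta)^{k-1}f$.

In case (A), $G\rho=g*\rho$ is a self-adjoint elliptic pseudodifferential operator on $M$, with principal symbol a positive multiple of $|\xi|^{s-d}$. Let $\Pi$ be the projection onto functions of mean zero. The operator $\Pi G\Pi+(1-\Pi)$ is self-adjoint and elliptic, and is injective by the positivity of $I$. Hence it is an isomorphism of $C^\infty(M)$. Let $\rho_f$ be the preimage of $\Pi f$, and put $b_f=\nabla(-\Delta_M)^{-1}\rho_f$.
\end{proof}

Throughout, $N$ is large and
\[ r=N^{-1/d},\qquad \beta_N=\beta r^s,\qquad \theta=N\beta_N=\beta N^{1-s/d},\qquad \nu=\sum_i\delta_{x_i}-N\mu .\]
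We write $\nu(f)=\int f\,d\nu$, and for a kernel $K$ we put
\[ [K]=\iint_{x\ne y}K(x,y)\,d\nu(x)\,d\nu(y).\]
With $F=\frac12[g(x-y)]$, the density \eqref{gibbs} is proportional to $\exp(-\beta_NF-\theta\sum_i\zeta(x_i))$. Error terms will be controlled by
\[ \cE=N+r^s\int_{\R^D}w(\xi)|\hat\nu(\xi)|^2d\xi+r^s\sum_{i\ne j,\ |x_i-x_j|\le r}|x_i-x_j|^{-s},\]
where $w(\xi)=|\xi|^{s-D}(1+r|\xi|)^{-2D}$.

\begin{lemma}\label{energy}
There are $c,C>0$ with $\ee\, e^{c\cE}\le e^{CN}$. In particular $\ee\,\cE^k\le C_kN^k$ for each $k\geq1$.
\end{lemma}

\begin{proof}
The interaction is a mixture of heat kernels:
\[ g(z)=c_s\int_0^\infty\big(e^{-|z|^2/t}-1_{s=0}\,e^{-1/t}\big)\,t^{-s/2-1}dt,\]
with $c_0=1/2$ and $c_s=1/\Gamma(s/2)$ for $s>0$. Let $\eta(t)=\min(1,t/r^2)^D$, and set
\[ g_1(z)=c_s\int_0^{r^2}(1-\eta(t))e^{-|z|^2/t}\,t^{-s/2-1}dt,\qquad g_2=g-g_1 .\]
Then $g_1\ge0$, and the range $|z|^2/4\le t\le|z|^2/2$ shows that $g_1(z)\ge c|z|^{-s}$ for $|z|\le r$. Balls of radius $t$ have $\mu$-measure $O(t^d)$, so $g_1*\mu\le Cr^{d-s}$.

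Put $\kappa_N=\frac N2 1_{s=0}\log r$. The function $g_2$ is continuous, and $Nr^sg_2(0)=-2\kappa_N+O(N)$. Since $\nu$ has mass zero,
\[ \iint g_2\,d\nu\,d\nu=c\int|\hat\nu(\xi)|^2\int_0^\infty\eta(t)\,t^{\frac{D-s}2-1}e^{-t|\xi|^2/4}\,dt\,d\xi\ge c'\int w|\hat\nu|^2,\]
as one sees by keeping $1\le t|\xi|^2\le2$. Now $2F=\iint g_2\,d\nu\,d\nu-Ng_2(0)+[g_1]$, so
\begin{equation}\label{lower} r^sF\ge c\,\cE+\kappa_N-CN.\end{equation}

To bound the partition function from below, we split $N\mu$ into probability densities $\mu_1,\dots,\mu_N$. Take nested grids of cubes of sides $2^jr$, $j\ge0$, ending with one cube of bounded size containing the support of $\mu$. At stage $j$, remove from each cube of side $2^jr$ as many pieces of mass one as its remaining mass allows. Each cube is left with mass less than one, and $O(N2^{-jd})$ of these cubes meet the support. Hence stage $j$ produces $O(N2^{-jd})$ pieces, and
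\[ \sum_i\log\operatorname{diam}(\operatorname{supp}\mu_i)\le N\log r+CN.\]
Let $q$ be the symmetrization of $\mu_1\otimes\dots\otimes\mu_N$. Then $q\le\frac{N^N}{N!}\mu^{\otimes N}\le C^N$, and
\[ r^s\int Fq=-\frac{r^s}2\sum_iI(\mu_i)\le\kappa_N+CN.\]
By Jensen's inequality, $\int e^{-\beta_NF-\theta\sum\zeta(x_i)}\ge e^{-\beta\kappa_N-CN}$. Together with \eqref{lower} and $\int e^{-\theta\zeta}\le C$, this proves the lemma.
\end{proof}

Call a kernel $K(x,y)=k(x,x-y)$ on $\R^D\times\R^D$ \emph{admissible} if it vanishes for $x$ outside a compact set and, for all multi-indices and all $z\ne0$,
\begin{equation}\label{adm} |\partial_x^\gamma\partial_z^{\gamma'}k(x,z)|\le C_{\gamma\gamma'}\,|z|^{-s-|\gamma'|}(1+|z|)^{-1}.\end{equation}
Lemma \ref{kernel} is a commutator estimate of the kind developed in \cite{LS}, \cite{S}, \cite{NRS}; see the survey \cite{Ro} for sharp versions. We can afford many derivatives, which permits a short proof.

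\begin{lemma}\label{kernel}
If $K$ is admissible, then $|[K]|\le Cr^{-s}\cE$. For a given compact set, $C$ is at most a constant times the largest of finitely many $C_{\gamma\gamma'}$.
\end{lemma}

\begin{proof}
Let $\chi_0$ be smooth, supported in the unit ball, and equal to one near $0$. The contribution of $k(x,z)\chi_0(z/r)$ is at most
\[ C\sum_{i\neq j,\ |x_i-x_j|\le r}|x_i-x_j|^{-s}+CN^2r^{d-s}\le Cr^{-s}\cE.\]
Split the rest smoothly into pieces $k_\lambda$ supported where $|z|\asymp\lambda$, for $\lambda=r,2r,4r,\dots$. These vanish on the diagonal. Integration by parts gives, for any fixed large $n$,
\[ |\hat k_\lambda(p,\xi)|\le C(1+|p|)^{-n}\lambda^{D-s}(1+\lambda)^{-1}(1+\lambda|\xi|)^{-n}.\]
The sum over $\lambda$ is at most $C(1+|p|)^{-n}w_0(\xi)$, where $w_0(\xi)=w(\xi)\min(1,|\xi|)^\delta$ and $\delta=\min(1,(D-s)/2)$. By Fourier inversion, these pieces contribute at most
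\[ C\iint(1+|p|)^{-n}w_0(\xi)\big(|\hat\nu(\xi)|^2+|\hat\nu(p+\xi)|^2\big)\,dp\,d\xi.\]
The function $w_0$ is integrable on the unit ball. Outside it, $w_0$ is comparable to $w_1(\xi)=(1+|\xi|)^{s-D}(1+r|\xi|)^{-2D}$, and $w_1(\xi-p)\le(1+|p|)^{3D}w_1(\xi)$. So $w_0*(1+|\cdot|)^{-n}\le Cw_1\le Cw$, which completes the proof.
\end{proof}

Suppose $K$ is symmetric and vanishes whenever $x$ and $y$ both lie outside a compact set. If $\chi$ is a cutoff equal to one on that set, then $(1-\chi(x))(1-\chi(y))K=0$, so
\begin{equation}\label{sym} [K]=[\chi(x)(2-\chi(y))K(x,y)].\end{equation}
This lets us apply Lemma \ref{kernel} to such kernels.

Finally we fix a system of test functions. Given $\chi\in C_c^\infty(U)$, with $\chi\equiv1$ in case (A), take a large cube in $\R^D$ containing its support. List the real trigonometric basis of the cube by increasing frequency, multiply by $\chi$, and call the resulting functions on $M$ $f_1,f_2,\dots$. Then $\|f_j\|_{C^k}\le C_kj^k$. Every smooth $f$ supported in $\{\chi=1\}$ can be written $\sum c_jf_j$, with $c_j$ decreasing faster than any power of $j$.

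\section{The Coulomb and Riesz gases}\label{riesz}

In this section $s$ is arbitrary, subject to (A) or (B). The goal is a central limit theorem, for almost every potential, for
\[ W=W(f)=\sqrt{\beta_N}\,\nu(f).\]

Test functions and vector fields are supported in a fixed compact set $L\subset U$, with $L=M$ in case (A). Each estimate uses finitely many derivatives, and $\|\cdot\|$ denotes the $C^m$ norm for a fixed, sufficiently large $m$. Say that a probability density $\mu'$ is \emph{close to} $\mu$ if $\mu'-\mu$ is smooth and supported in $L$, $\mu'\ge\mu/2$, and $\|\mu'-\mu\|\le1$. Then $\mu'$ is the equilibrium density of $V-g*(\mu'-\mu)$, with the same $\zeta$. The constants in Section \ref{back} and in the lemmas below are uniform over such $\mu'$. Indeed, they involve the density only through its support, its supremum, and a lower bound and finitely many derivatives on $L$.

Since $1/w\le(1+|\xi|)^{3D}$, the Cauchy--Schwarz inequality gives
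\begin{equation}\label{crude} |\nu(f)|\le C\|f\|\,(r^{-s}\cE)^{1/2}.\end{equation}

For a smooth tangent vector field $v$, extended to $\R^D$ with compact support, let $\Phi_t$ be its flow and put
\[ \cD=\sum_iv(x_i)\cdot\nabla_{x_i},\qquad \rho^v=-\dv(\mu v),\qquad f^v=g*\rho^v,\]
\[ K_j(x,y)=\partial_t^j\big|_{t=0}\,g(\Phi_tx-\Phi_ty).\]
Lemma \ref{deriv} differentiates the energy along the flow, as in the transport method of \cite{LS}.

\begin{lemma}\label{deriv}
With $v'=\rho^vv/\mu$,
\begin{align*}
\cD F&=\tfrac12[K_1]+N\nu(f^v),\\
\cD^2F&=\tfrac12[K_2]+N\nu\big(f^{v'}+2v\cdot\nabla f^v\big)+N^2I(\rho^v).
\end{align*}
Moreover $|[K_j]|\le C\|v\|^jr^{-s}\cE$ for $j=1,2$.
\end{lemma}

\begin{proof}
Let $\mu_t$ be the image of $\mu$ under $\Phi_t$. The difference $\mu_t-\mu$ is smooth and compactly supported, and its first two derivatives at $t=0$ are $\rho^v$ and $\rho^{v'}$. Moving all particles by $\Phi_t$ replaces $\nu$ by $(\Phi_t)_*\nu+N(\mu_t-\mu)$. It therefore replaces $F$ by
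\[ \tfrac12[g(\Phi_tx-\Phi_ty)]+N\nu\big((g*(\mu_t-\mu))\circ\Phi_t\big)+\tfrac12N^2I(\mu_t-\mu).\]
Differentiation gives the two formulas.

Put $z=x-y$ and $\delta v=v(x)-v(x-z)$. Then
\[ K_1=\nabla g(z)\cdot\delta v,\qquad K_2=\nabla^2g(z)(\delta v,\delta v)+\nabla g(z)\cdot\delta(v\cdot\nabla v).\]
For $x$ in a compact set, $|\partial_x^\gamma\partial_z^{\gamma'}\delta v|\le C\min(1,|z|)|z|^{-|\gamma'|}$. So $K_1$ and $K_2$ become admissible after the substitution \eqref{sym}, and Lemma \ref{kernel} applies.
\end{proof}

Define
\[ S=\beta_N\cD F-\sum_i\dv v(x_i).\]
If $v=\nabla\psi$, then $-S$ is the result of applying to $\sum\psi(x_i)$ the generator of the Langevin diffusion for \eqref{gibbs}. This diffusion plays the part of the heat flow in \cite{F}, and the next lemma is the infinitesimal form of its reversibility.

\begin{lemma}\label{ward}
We have $\ee[SY]=\ee[\cD Y]$ when $Y$ is $S$, $W$, or $\phi(W)$ with $\phi$ as in Lemma \ref{stein}. Consequently
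\[ |\ee\,\nu(f^v)|\le C\|v\|/\beta_N,\qquad|\ee\,\nu(f)|\le C\|f\|/\beta_N.\]
\end{lemma}

\begin{proof}
Let $p$ be the density of the gas. The flow preserves $\zeta$ and the set of configurations of distinct points. On that set, the $t$-derivative of the pullback of $Yp\,dx_1\cdots dx_N$ is the pullback of $(\cD Y-SY)p\,dx_1\cdots dx_N$. The latter is integrable by Lemmas \ref{energy} and \ref{deriv}. Pullback preserves integrals, so integrating over configurations and $t\in[0,1]$ proves the identity.

Taking $Y=1$ gives $N\beta_N\,\ee\,\nu(f^v)=O(N\|v\|)$. For the last bound take $v=b_f/\mu$, so that $f^v-f$ is constant.
\end{proof}

From now on $v=b_f/\mu$. By Lemma \ref{deriv},
\begin{equation}\label{eigen} T:=\frac S{N\sqrt{\beta_N}}=W+R,\qquad R=R(f)=\frac{\frac12\beta_N[K_1]-\sum_i\dv v(x_i)}{N\sqrt{\beta_N}}.\end{equation}
For a Coulomb gas with $\mu$ constant on $U$, the field $v$ is a multiple of $\nabla f$, and \eqref{eigen} says that $W$ is an eigenfunction of the generator up to the remainder $R$. In general $R$ is linear in $f$, and
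\begin{equation}\label{Rbound} |R|\le C\|f\|\,\beta_N^{-1/2}\,\cE/N.\end{equation}
For $s>0$ this bound diverges. The variance of $R$ can nevertheless be expressed through the excess variance
\[ e(f)=\Var W(f)-\sigma^2(f).\]

\begin{lemma}\label{excess}
\begin{enumerate}
\item $\ee\,T^2=\sigma^2(f)+O(\|f\|^2/\theta)$.
\item $\Var R=e(f)+O(\|f\|^2/\theta)$. In particular $e(f)\ge-C\|f\|^2/\theta$.
\item If $f$ is not constant, then
\[ d_{TV}\big(W-\ee W,\,N(0,\sigma^2(f))\big)\le C_f\big(|e(f)|^{1/2}+\theta^{-1/2}\big).\]
\item If $f=\sum c_jf_j$ with rapidly decreasing $c_j$, then
\[ |e(f)|^{1/2}\le\sum_j|c_j|\big(|e(f_j)|^{1/2}+C\|f_j\|\theta^{-1/2}\big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{ward}, $\ee\,T=0$ and
\[ \ee\,T^2=\frac{\ee\,\cD S}{N^2\beta_N}=\frac{\ee\,\cD^2F}{N^2}+O(\|f\|^2/\theta).\]
Insert the formula for $\cD^2F$. Its last term gives $\sigma^2(f)$. Its first term contributes $O(\|f\|^2/\theta)$ by Lemmas \ref{energy} and \ref{deriv}, and so does its middle term by the two bounds of Lemma \ref{ward}. This proves part 1.

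Next let
\[ \Gamma=\frac{\cD W}{N\sqrt{\beta_N}}=\frac1N\sum_i(v\cdot\nabla f)(x_i)=\sigma^2(f)+\frac1N\nu(v\cdot\nabla f).\]
Lemma \ref{ward} gives $\ee[TW]=\ee\,\Gamma=\sigma^2(f)+O(\|f\|^2/\theta)$. Part 2 follows, since
\[ \Var R=\ee\,T^2-2\ee[TW]+\Var W.\]

For part 3, write $T=(W-\ee W)+(R-\ee R)$. By Lemma \ref{ward}, the variables $W-\ee W$, $R-\ee R$ and $\Gamma$ satisfy the hypothesis of Lemma \ref{stein}. By \eqref{crude}, $\ee|\Gamma-\sigma^2(f)|\le C_f\theta^{-1/2}$, and part 2 bounds $\ee|R-\ee R|$. Part 4 follows from part 2 and the triangle inequality for the seminorm $(\Var R(f))^{1/2}$, which is continuous in $f$ by \eqref{Rbound}.
\end{proof}

So asymptotic normality follows once the variance has the predicted value. The next lemma shows that it does for most potentials on a line.

\begin{lemma}\label{average}
Let $V'$ have equilibrium density $\mu'$. Let $J$ be an interval such that $\mu'$ and all $\mu'-t\rho_f$, $t\in J$, are close to $\mu$, and suppose that $V'-V+g*(\mu'-\mu)$ is constant. Let $e_t(f)$ be the excess variance for the potential $V'+tf$. Then
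\[ \int_J|e_t(f)|\,dt\le\frac{C\,(\|f\|+|J|\,\|f\|^2)}\theta.\]
\end{lemma}

\begin{proof}
The equilibrium density of $V'+tf$ is $\mu'-t\rho_f$. By Lemma \ref{ward},
\[ \frac1N\,\ee_t\sum_if(x_i)=\int f\mu'\,dx-t\sigma^2(f)+O(\|f\|/\theta),\qquad t\in J.\]
By \eqref{gibbs}, the derivative of the left side is $-\Var_tW$. Hence $\int_Je_t(f)\,dt=O(\|f\|/\theta)$. Finally $|e_t(f)|\le e_t(f)+C\|f\|^2/\theta$ by part 2 of Lemma \ref{excess}.
\end{proof}

We can now prove the first main theorem. Fix $\chi$ and $f_1,f_2,\dots$ as in Section \ref{back}, and take $L=\operatorname{supp}\chi$. Let $\tau_1,\tau_2,\dots$ be independent and uniform on $[-1,1]$, and put
\[ V^\tau=V+\alpha\sum_jj^{-A}\tau_jf_j.\]
For the gas with the fixed potential $V^\tau$, define
\[ \widetilde W=\sqrt{\beta N^{-s/d}}\,\Big(\sum_if(x_i)-\ee\sum_if(x_i)\Big),\]
\[ \Delta_N(f,\tau)=d_{TV}\big(\widetilde W,N(0,\sigma^2(f))\big)^2+\big|\Var\widetilde W-\sigma^2(f)\big|.\]

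\begin{theorem}\label{generic}
Assume (A) or (B), and let $\beta>0$. For $A$ sufficiently large there is $\alpha_0>0$ such that the following hold for $0<\alpha\le\alpha_0$. Here $f$ ranges over the smooth nonconstant functions supported in $\{\chi=1\}$.
\begin{enumerate}
\item With $C_f$ independent of $\alpha$ and $N$,
\[ \ee_\tau\,\Delta_N(f,\tau)\le\frac{C_f}{\alpha N^{1-s/d}}.\]
\item Fix $\alpha$ and $0<\kappa<1-s/d$. For almost every $\tau$ there is a set $\mathcal B$ of integers, with $O(n^{s/d+\kappa}\log^2n)$ elements up to $n$, such that
\[ \Delta_N(f,\tau)\le C_fN^{-\kappa}\qquad\text{for all $f$ and all }N\notin\mathcal B.\]
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{solve}, $\|\rho_{f_j}\|$ grows at most polynomially in $j$. Choose $A$ and $\alpha_0\le1$ so that every finite partial sum of $\mu-\alpha\sum j^{-A}\tau_j\rho_{f_j}$ is close to $\mu$, for every $\tau$.

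Suppose first that the series defining $V^\tau$ is truncated after $n\ge j$ terms. Condition on all variables except $\tau_j$, and apply Lemma \ref{average} with $J=[-\alpha j^{-A},\alpha j^{-A}]$. This gives
\begin{equation}\label{ej} \ee_\tau|e(f_j)|\le\frac{Cj^{A+2m}}{\alpha\theta}.\end{equation}
As $n\to\infty$ the potentials converge uniformly, so for fixed $N$ the laws of the gas converge in total variation. Inequality \eqref{ej} and parts 3 and 4 of Lemma \ref{excess} involve only the laws of bounded linear statistics, and their constants do not depend on $n$. They therefore hold for $V^\tau$ itself.

Let $Y_N(\tau)=\sum_jj^{-A-2m-2}|e(f_j)|$. Then $\ee_\tau Y_N\le C/(\alpha\theta)$. Parts 3 and 4 of Lemma \ref{excess} and the Cauchy--Schwarz inequality give
\[ \Delta_N(f,\tau)\le C_f\,(Y_N(\tau)+1/\theta),\]
which proves part 1.

For part 2, the series $\sum_NY_NN^{-s/d}(\log N)^{-2}$ has finite expectation, so it converges almost surely. Let $\mathcal B$ consist of the $N$ with $Y_N>N^{-\kappa}$, together with the finitely many small $N$ excluded in Section \ref{back}. Each large $N\le n$ in $\mathcal B$ contributes at least $n^{-\kappa-s/d}(\log n)^{-2}$ to the series. The bound on the size of $\mathcal B$ follows.
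\end{proof}

The set $\mathcal B$ has density zero and does not depend on $f$, so the Cram\'er--Wold device gives joint convergence outside it. Since $\nu(f)=\int(g*\nu)\rho_f\,dx$, the centered potential $\sqrt{\beta_N}\,(g*\nu-\ee\, g*\nu)$, tested against the functions $\rho_f$, converges to the Gaussian field with covariance $g$. For the Coulomb gas this is the Gaussian free field.

\section{The logarithmic gas}\label{log}

Now let $s=0$, so that $\beta_N=\beta$ and $\theta=\beta N$. We prove the central limit theorem with no perturbation and no exceptional set, by showing that $R$ converges to a constant. From \eqref{eigen}, \eqref{Rbound} and part 1 of Lemma \ref{excess} we already know that
\begin{equation}\label{tight} \ee\,\nu(f)^2\le C\|f\|^2\end{equation}
for $f$ supported in a given compact subset of $U$.

A \emph{symbol} is a smooth function $a(x,\omega)$ of a point $x\in M$ and a nonzero tangent vector $\omega$ at $x$, homogeneous of degree zero in $\omega$, and vanishing for $x$ outside a compact subset of $U$. Convergence of symbols means $C^\infty$ convergence on the unit tangent bundle, with supports in a fixed compact set.

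A \emph{polar kernel} is a smooth function $K(x,y)$ of distinct points of $M$, vanishing for $x$ outside a compact subset of $U$, such that in any chart $K(u,u-t\omega)$ extends to a smooth function of $u$, $\omega\in S^{d-1}$ and small $t\ge0$. In case (B) we also require \eqref{adm} for $|z|\ge1$. The value at $t=0$ is the symbol of $K$. These notions do not depend on the chart, because a change of coordinates turns the difference $t\omega$ into $t$ times a smooth nonvanishing vector function of $(u,t,\omega)$.

Lemma \ref{polar} shows that to leading order $[K]$ depends only on the symbol.

\begin{lemma}\label{polar}
A polar kernel $K$ is the restriction to $M\times M$ of an admissible kernel. If its symbol is zero, then $\ee|[K]|=o(N)$.
\end{lemma}

\begin{proof}
A smooth function of $(u,t,\omega)$, viewed as a function of $u$ and $z=t\omega$, has derivatives $\partial_u^\gamma\partial_z^{\gamma'}$ of size $O(|z|^{-|\gamma'|})$ near $z=0$. There is an extra factor $|z|$ if it vanishes at $t=0$. This gives the first claim in case (B).

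In case (A), smooth kernels extend directly. By a partition of unity we may thus assume that $K$ is compactly supported in $\Omega\times\Omega$, where $\Omega\subset M$ is so small that the orthogonal projection $\pi$ onto a tangent space is a chart on $\Omega$ and $|\pi(x-y)|\ge|x-y|/2$ there. Write $K=k_0(\pi x,\pi(x-y))$ on $\Omega\times\Omega$, and set
\[ k(x,z)=\chi_1(x)\chi_1(x-z)\chi_2(z/|z|)\,k_0(\pi x,\pi z).\]
Here $\chi_1\in C_c^\infty(\R^D)$ vanishes on $M\setminus\Omega$ and equals one on both projections of the support of $K$. The cutoff $\chi_2(\omega)$ is one for $|\pi\omega|\ge1/2$ and zero for $|\pi\omega|\le1/4$. This is an admissible extension, and it keeps the extra factor $|z|$ when the symbol is zero.

Suppose now that the symbol is zero, and let $0<\delta<1$. The kernel $k(x,z)\chi_0(z/\delta)$ satisfies \eqref{adm} with constants $O(\delta)$. By Lemmas \ref{energy} and \ref{kernel} it contributes $O(\delta N)$ to $\ee|[K]|$. The remaining kernel $K'$ is smooth and vanishes near the diagonal. Choose $\chi$ equal to one on its support in $x$, and expand in that variable:
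\[ K'(x,y)=\sum_jf_j(x)h_j(y).\]
The $h_j$ are continuous, tend to zero at infinity, and have rapidly decreasing sup norms. By \eqref{tight},
\[ \ee|[K']|\le C\sum_j\|f_j\|\,\big(\ee\,\nu(h_j)^2\big)^{1/2}.\]
We have $|\nu(h)|\le2N\sup|h|$, and the proof of \eqref{crude} applies to any function in $C_c^\infty(\R^D)$. Uniform approximation therefore gives $\ee\,\nu(h_j)^2=o(N^2)$ for each $j$. Dominated convergence yields $\ee|[K']|=o(N)$, and we let $\delta\to0$.
\end{proof}

Using charts and a partition of unity, choose for each symbol $a$ a polar kernel $K_a$ with that symbol, depending linearly and continuously on $a$. Put $\Lambda_N(a)=[K_a]/N$. By Lemma \ref{polar}, any other polar kernel with symbol $a$ gives the same variable up to $o(1)$ in $L^1$. By Lemmas \ref{energy} and \ref{kernel}, $\sup_N\ee|\Lambda_N(a)|$ is bounded by a constant times a $C^k$ norm of $a$, for symbols supported in a fixed compact set. Writing $x_-=\max(-x,0)$, it follows that
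\[ \cP=\{a:\ \ee\,\Lambda_N(a)_-\to0\text{ as }N\to\infty\}\]
is a convex cone, closed under convergence of symbols. By Riemann sums, it is also closed under integration of a smooth compact family of symbols against a nonnegative weight.

Maps preserving $\mu$ supply elements of $\cP$.

\begin{lemma}\label{variation}
Let $\Phi$ be a diffeomorphism of $M$ which preserves $\mu$ and is the identity outside a compact subset of $U$. Then $-\log(|d\Phi_x\omega|/|\omega|)$ belongs to $\cP$.
\end{lemma}

\begin{proof}
Let $K(x,y)=-\log(|\Phi x-\Phi y|/|x-y|)$. After the substitution \eqref{sym}, this is a polar kernel with the stated symbol. Moving the particles by $\Phi$ adds $\frac12[K]$ to $F$ and leaves $\sum\zeta(x_i)$ unchanged. The logarithm of the Jacobian of $\Phi$ is a function $h\in C_c^\infty(U)$, equal on $U$ to $\log\mu-\log\mu\circ\Phi$. Thus $\int h\mu\,dx=0$, and a change of variables gives
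\[ \ee\exp\Big(-\frac\beta2[K]+\nu(h)\Big)=1.\]
Since $\max(x,0)\le e^x$, we get $\frac\beta2\,\ee\,[K]_-\le1+\ee|\nu(h)|$. This is bounded, by \eqref{tight}.
\end{proof}

Near any point of $U$ there is a chart in which $\mu$ is Lebesgue measure: in any chart, replace the first coordinate by the integral of the density in that direction. Fix such a chart, with domain $\Omega\subset\R^d$. Let $\langle\cdot,\cdot\rangle_u$ and $|\cdot|_u$ denote the metric of $M$ at $u\in\Omega$. For an invertible matrix $G$ put
\[ a_G(u,\omega)=-\log\frac{|G\omega|_u}{|\omega|_u}.\]
Next we localize Lemma \ref{variation}.

\begin{lemma}\label{local}
Let $\varphi$ be a volume preserving diffeomorphism of $\R^d$, equal to the identity outside a compact set. Let $0\le h\in C_c^\infty(\Omega)$. Then
\[ h(u)\int_{\R^d}a_{D\varphi(y)}(u,\omega)\,dy\in\cP.\]
\end{lemma}

\begin{proof}
For small $\ell>0$ and $c\in\operatorname{supp}h$, apply Lemma \ref{variation} to $u\mapsto c+\ell\varphi((u-c)/\ell)$. Integrate the resulting symbols against $\ell^{-d}h(c)\,dc$, and substitute $c=u-\ell y$. This shows that
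\[ -\int h(u-\ell y)\,\log\frac{|D\varphi(y)\omega|_{u+\ell(\varphi(y)-y)}}{|\omega|_u}\,dy\in\cP.\]
The integrand vanishes for $y$ outside a fixed compact set and is smooth in $(\ell,u,\omega)$. So these symbols converge to the stated one as $\ell\to0$.
\end{proof}

Lemma \ref{shear} is the main step. Rotating an ellipsoid within itself produces a uniform shear inside it and a large strain in a thin shell. The cost of the shell is only logarithmic in the strain, and so it disappears with the thickness.

\begin{lemma}\label{shear}
Let $B(x)$ be a smooth field of traceless endomorphisms of the tangent spaces of $M$, compactly supported in $U$. Then
\[ \Lambda_N\big(\langle B(x)\omega,\omega\rangle/|\omega|^2\big)\to0\quad\text{in }L^1.\]
\end{lemma}

\begin{proof}
We may assume $d\ge2$, and by a partition of unity we may work in one chart as above. First let $B$ be a constant matrix such that $P^{-1}BP$ is antisymmetric for some invertible $P$. Fix $t>0$ and $0\le h\in C_c^\infty(\Omega)$.

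For small $\epsilon$, let $\eta_\epsilon$ be smooth, equal to one on $[0,1]$ and zero on $[1+\epsilon,\infty)$, with $|\eta_\epsilon'|\le2/\epsilon$. Put
\[ \varphi(y)=\exp\big(t\,\eta_\epsilon(|P^{-1}y|)\,B\big)\,y.\]
In the coordinates $P^{-1}y$ this map rotates each sphere about the origin. So it is a volume preserving diffeomorphism, whose inverse is obtained by changing the sign of $t$. We have $D\varphi=e^{tB}$ on the ellipsoid $E=\{|P^{-1}y|\le1\}$. On the surrounding shell $\Sigma$, of volume $O(\epsilon)$, both $D\varphi$ and its inverse have norm $O(1/\epsilon)$. Elsewhere $\varphi$ is the identity.

Let $p$ be a smooth probability density for Haar measure on $SO(d)$. Apply Lemma \ref{local} to $y\mapsto Q^{-1}\varphi(Qy)$ and integrate against $p(Q)\,dQ$. We obtain
\begin{equation}\label{cone} h\,|E|\int a_{Q^{-1}e^{tB}Q}\;p(Q)\,dQ+h\,a^\epsilon\in\cP,\end{equation}
where
\[ a^\epsilon(u,\omega)=\int_\Sigma\int a_{Q^{-1}D\varphi(y)Q}(u,\omega)\,p(Q)\,dQ\,dy.\]

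We claim that $ha^\epsilon\to0$ as a symbol. Fix a Euclidean unit vector $\omega_0$, write $\omega=O\omega_0$ with $O\in SO(d)$, and replace $Q$ by $QO^{-1}$. With $\xi=Q^{-1}D\varphi(y)Q\omega_0$,
\[ a^\epsilon(u,O\omega_0)=-\int_\Sigma\int\log\frac{|O\xi|_u}{|O\omega_0|_u}\;p(QO^{-1})\,dQ\,dy.\]
The vector $\xi$ does not depend on $(u,O)$, and its Euclidean length satisfies $|\log|\xi||\le C\log(1/\epsilon)$. The logarithm in the integrand is $\log|\xi|$ plus a smooth function of $(u,O,\xi/|\xi|)$. Hence each derivative in $(u,O)$ of the left side is $O(\epsilon\log(1/\epsilon))$ on the support of $h$, which proves the claim.

In \eqref{cone}, let $\epsilon\to0$, and then let $p$ concentrate at the identity. As $\cP$ is closed, $h\,a_{e^{tB}}\in\cP$. Dividing by $t$ and letting $t\to0$ gives
\[ -h(u)\,\langle B\omega,\omega\rangle_u/|\omega|_u^2\in\cP.\]
The same holds for $-B$, so the lemma is true for the field $hB$.

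Every function in $C_c^\infty(\Omega)$ is a difference of nonnegative ones. It remains to note that the matrices $B$ just used span the traceless matrices. In terms of matrix units, they include $E_{ij}-E_{ji}$ and $E_{ij}-4E_{ji}$ for $i\ne j$, so their span contains $E_{ij}$. The span is invariant under conjugation, so it also contains the rank one nilpotent matrix $E_{ii}-E_{jj}-E_{ij}+E_{ji}$, and hence $E_{ii}-E_{jj}$.
\end{proof}

These lemmas yield the second main theorem.

\begin{theorem}\label{logthm}
Let $s=0$ and $\beta>0$, and assume (A) or (B). For every nonconstant $f\in C_c^\infty(U)$, as $N\to\infty$,
\[ \sum_{i=1}^Nf(x_i)-N\int f\mu\,dx\]
converges in total variation, with its first two moments, to the normal law with mean and variance
\[ \Big(\frac1{2d}-\frac1\beta\Big)\int_U\rho_f\log\mu\,dx\qquad\text{and}\qquad\frac{\sigma^2(f)}\beta.\]
\end{theorem}

\begin{proof}
Let $v=b_f/\mu$. After the substitution \eqref{sym}, the kernel
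\[ K_1(x,y)=-\frac{(v(x)-v(y))\cdot(x-y)}{|x-y|^2}\]
is polar, with symbol $-\langle\nabla_\omega v,\omega\rangle/|\omega|^2$. The covariant derivative $\nabla v$ is the sum of a traceless field and $(\dv v)/d$ times the identity. By Lemmas \ref{polar} and \ref{shear},
\[ [K_1]/N=-\tfrac1d\,\Lambda_N(\dv v)+o(1)\quad\text{in }L^1.\]
A function $h\in C_c^\infty(U)$ is the symbol of $h(x)\chi(y)$, where $\chi\in C_c^\infty(U)$ is one on the support of $h$. Moreover
\[ [h(x)\chi(y)]=\nu(h)\nu(\chi)-\sum_ih(x_i).\]
So \eqref{tight} gives $\Lambda_N(h)\to-\int h\mu\,dx$ in $L^1$. Substituting in \eqref{eigen},
\[ R\to\frac1{\sqrt\beta}\Big(\frac\beta{2d}-1\Big)\int\mu\dv v\,dx\quad\text{in }L^1.\]
By \eqref{Rbound} and Lemma \ref{energy}, $R$ is bounded in $L^4$, so the convergence holds in $L^2$. Thus $\Var R\to0$. Parts 2 and 3 of Lemma \ref{excess} now show that $\Var W\to\sigma^2(f)$, and that $W-\ee W$ converges in total variation to $N(0,\sigma^2(f))$. Finally $\ee W=-\ee R$, and
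\[ \int\mu\dv v\,dx=-\int_U b_f\cdot\nabla\log\mu\,dx=-\int_U\rho_f\log\mu\,dx.\]
Since $\nu(f)=W/\sqrt\beta$, the theorem follows.
\end{proof}

On $S^d$ with the uniform probability measure, the kernel $-\log|x-y|$ acts on spherical harmonics of degree $\ell\ge1$ by the factor $\Gamma(d)\Gamma(\ell)/(2\Gamma(\ell+d))$. This gives the variance displayed in the introduction.

\end{document}
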